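# Arithmetic Factorization and Small Curves

Claude

*Autonomous unpublished manuscript*

## The essential minimum of the Takhtajan–Zograf height, and its application to Faltings heights in large genus

**Abstract.** The Takhtajan–Zograf form is the Chern form of a metrized line bundle, so it defines a height on the moduli space of once punctured curves. We prove that the essential minimum of this height tends to zero as the genus $g$ tends to infinity. As an application, the curves over $\overline{\mathbb Q}$ of Faltings height $O(g^{13/7}\log g)$ are Zariski dense in $\mathcal M_g$. The proof factorizes integral sections along the boundary of moduli space. Its main step is a bound for their multiplicity along the locus of rational nodal curves, which we deduce from a large deviation estimate for random ribbon graphs.

**Contents**

§1. Introduction

§2. Two metrics and factorization along the boundary

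§3. Ribbon graphs and the size of sections

§4. Short curves on random ribbon graphs

§5. The multiplicity estimate and essential minima

## §1. Introduction

Weng [We] showed, with Fujiki, that the Takhtajan–Zograf Kähler form comes from a metrized line bundle. He proposed to study the global geometry of moduli spaces by factorizing such bundles along the boundary. Wolpert [Wo2] later gave a simple description of a metric with this curvature, and Freixas i Montplet [Fr] placed it in an arithmetic Riemann–Roch theorem. So there is a Takhtajan–Zograf height $h_{\rm TZ}$ on $\mathcal M_{g,1}(\overline{\mathbb Q})$, alongside the stable Faltings height $h_{\rm F}$ on $\mathcal M_g(\overline{\mathbb Q})$.

A basic global question is how small these heights can be on a *general* curve. The answer is measured by the essential minimum, the infimum of all $c$ for which the points of height at most $c$ are Zariski dense. For $g=1$ the essential minimum of $h_{\rm F}$ has been studied closely ([BMR], [BMQS]). For large $g$ the moduli space is of general type, and the general curve has no equation with free parameters. Javanpeykar [Ja] bounds heights in terms of the Belyi degree, but only finitely many curves have a given Belyi degree. We know of no earlier estimate for the growth of either essential minimum with $g$.

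In this paper we prove, with an absolute constant $C$,
$$-C\,\frac{\log g}{g}\ \le\ \operatorname{ess}(h_{\rm TZ},\mathcal M_{g,1})\ \le\ C\,\frac{\log g}{g^{1/7}},\qquad \operatorname{ess}(h_{\rm F},\mathcal M_g)\ \le\ C\,g^{13/7}\log g .$$
In particular, the first essential minimum tends to $0$. (See Theorems 5.3.1 and 5.3.2.)

We do not construct the small curves directly. By a theorem of Ballaÿ [Ba] and Qu–Yin [QY], it is enough to show that no nonzero integral section is very small. The leading term of such a section along the locus of irreducible rational curves with $g$ nodes is a rational function with integer coefficients. This bounds the norm from below in terms of the multiplicity along that locus. (See Proposition 2.3.1.)

The main difficulty is to bound this multiplicity. Short disjoint curves on a surface where the section is large give such a bound, by the Schwarz lemma on a plumbing family. Bakker and Grushevsky [BG] use plumbing at one node in this spirit to bound the slope of $\overline{\mathcal M}_g$. We need about $g$ nodes at once, and the curves must be shorter than the square root scale reached in Parlier's theorem on cut systems [Pa].

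We overcome this in two steps. First, multiplying by auxiliary sections lets us move the place where a section is large out of any set of sufficiently small exponential measure. (See Proposition 3.3.2, which rests on Berman's local Morse inequality [Be].) Second, outside such a set, a ribbon graph with Kontsevich's random metric carries the required curves on most of its handles. (See Theorem 4.1.1.) The remaining handles are treated by induction on the genus.

Throughout, $C$ denotes a positive constant that may change from line to line. It is absolute unless we say otherwise.

## §2. Two metrics and factorization along the boundary

**(2.1)** Let $\overline{\mathcal M}_{g,1}$ be the moduli stack over $\mathbb Z$ of stable curves with one marked point $P$. Put $d=3g-2$, and let $L$ be the cotangent line bundle at $P$. Over $\mathbb C$ it is nef, and $L^d=1/(24^g g!)>0$ ([Ko]). Unless stated otherwise, $g\ge2$.

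Let $X$ be a smooth pointed complex curve and $\mathbb D$ the unit disc. For $s\in L^m|_X$ and a holomorphic map $\varphi:(\mathbb D,0)\to(X,P)$, write $s(\varphi)$ for the value of $s$ on $\varphi'(0)^{\otimes m}$. Call $\varphi$ a *disc at $P$* if it is injective. Let $\varpi:\mathbb D\to X$ extend the covering $\mathbb D\setminus\{0\}\to X\setminus\{P\}$ attached to the cusp. Define
$$|s|_{\rm TZ}=|s(\varpi)|,\qquad |s|_{\rm S}=\sup\{|s(\varphi)|:\varphi\text{ a disc at }P\}.\tag{2.1.1}$$
The first is Wolpert's metric, whose Chern form on $L$ is $\frac43\omega_{\rm TZ}$ ([Wo2]; compare [We, Theorem 7.3.1]). We call the second the *Strebel metric*.

Every disc at $P$ lifts through $\varpi$. By Shimizu's lemma, $\varpi$ is injective on $|q|<e^{-2\pi}$. Hence the Schwarz lemma gives
$$e^{-2\pi m}|s|_{\rm TZ}\le |s|_{\rm S}\le |s|_{\rm TZ}.\tag{2.1.2}$$

The metric $|\cdot|_{\rm TZ}$ extends continuously to $\overline{\mathcal M}_{g,1}(\mathbb C)$. Indeed, in a family of stable curves the hyperbolic metric is continuous away from nodes and punctures ([Wo1], [Fr]). On a fixed coordinate disc at $P$ it equals $|dq|/(|q|\log|q|^{-1})$, where $q$ is a lift through $\varpi$. These lifts are bounded and univalent. They cannot tend to $0$, since by Koebe's theorem the metric would then tend to $0$. So they converge, up to rotation, to the lift on the limit curve.

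For a pointed curve over a number field $K$ with stable reduction, $h_{\rm TZ}$ is the arithmetic degree of the pull-back of $(L,|\cdot|_{\rm TZ})$ to $\operatorname{Spec}\mathcal O_K$, divided by $[K:\mathbb Q]$. The height $h_{\rm F}$ is defined likewise from the determinant $\lambda$ of the Hodge bundle, with the inner product $\frac i2\int\eta\wedge\bar\eta'$.

For a global section $s$ of $L^m$ we put
$$\|s\|=\sup_{\mathcal M_{g,1}(\mathbb C)}|s|_{\rm S}.$$

**(2.2)** We recall the structure of the boundary ([Kn]). The clutching morphism onto a closed stratum is finite and unramified over $\mathbb Z$. Its conormal bundle is $\bigoplus_e L_{e'}\otimes L_{e''}$, where $e$ runs over the nodes and $L_{e'},L_{e''}$ are the cotangent lines to the two branches.

Expand a nonzero section $s$ of $L^m$ as $\sum s_{\mathbf n}\prod q_e^{n_e}$ in local equations $q_e$ of the boundary branches. For positive weights $\alpha_e$, set
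$$v_\alpha(s)=\min\Big\{\sum\alpha_en_e:s_{\mathbf n}\ne0\Big\}.$$
This is a valuation, independent of the choices. Each coefficient of minimal weight is a global section of $L^m\otimes\bigotimes_e(L_{e'}\otimes L_{e''})^{n_e}$ on the source of the clutching morphism.

We use two kinds of strata.

(i) $N_g$ is the closure of the locus of irreducible rational curves with $g$ nodes. With all weights equal to $1$ we obtain the multiplicity $\nu(s)$ along $N_g$. For $g\ge1$ put
$$\mu_g=\sup\{\nu(s)/m:\ m\ge1,\ 0\ne s\in H^0(\overline{\mathcal M}_{g,1,\mathbb C},L^m)\}<\infty .$$

(ii) For $1\le h<g$, the general curve of $Z_h$ has two components. One is rational, contains $P$, and has $g-h$ nodes. The other is smooth of genus $h$ and is attached at a separating node. Let $v_{h,\theta}$ be the valuation with weight $\theta$ on the separating node and weight $1$ on the others.

**Lemma 2.2.1.** *If $\theta>0$ and $\theta\ge\mu_h$, then $\nu(s)\le v_{h,\theta}(s)$.*

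*Proof.* Take a nonzero coefficient $s_{\mathbf n}$ of minimal weight, and let $n_0$ be its exponent at the separating node. For a general rational component $Y$, its restriction to $\{Y\}\times\overline{\mathcal M}_{h,1}$ is a nonzero section of $L^{n_0}$. This section has multiplicity at most $\mu_hn_0$ along $N_h$. Thus, at a general point of $\{Y\}\times N_h$, the expansion of $s$ has a term whose total degree in the $g$ nonseparating nodes is at most $v_{h,\theta}(s)$. These $g$ nodes define a branch of $N_g$. ∎

We compare leading terms with norms by plumbing. Let $X_0$ be a stable curve with disjoint unit coordinate discs $z_{e'},z_{e''}$ at the branches of its nodes. Let $\varphi$ be a disc at $P$ disjoint from them. The equations $z_{e'}z_{e''}=q_e$ define a family $X_q$ over the unit polydisc. The $q_e$ are local equations of the boundary branches, and $\varphi$ is a disc in every $X_q$. Hence
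$$f_s(q):=s|_{X_q}(\varphi)\ \text{ is holomorphic, and }\ |f_s|\le\|s\|.\tag{2.2.1}$$

**(2.3)** Integrality enters through the following inequality.

**Proposition 2.3.1.** *Let $s$ be a nonzero section of $L^m$ over $\mathbb Z$. Then*
$$\log\|s\|\ge-\frac{2m}{g}-2\nu(s)(\log g+C).$$

*Proof.* The symmetric powers of the conormal bundle of $\overline{\mathcal M}_{0,2g+1}\to\overline{\mathcal M}_{g,1}$ are flat over $\mathbb Z$. So $s$ vanishes to order $\nu(s)$ over $\mathbb Z$, and its leading coefficients are integral. Choose a nonzero one.

Put $P$ at $0\in\mathbb P^1$ and the branches of the nodes at $z_1,\dots,z_{2g}$, and trivialize all cotangent lines by $dz$. The coefficient becomes a nonzero element
$$R\in\mathbb Z[z_j^{\pm1},(z_i-z_j)^{-1}].$$
Nonzero integer polynomials have nonnegative logarithmic Mahler measure, while $z_j$ and $z_i-z_j$ have measure zero. So the mean of $\log|R|$ on the torus $|z_1|=\dots=|z_{2g}|=1$ is nonnegative.

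For distinct points on this torus, put $\rho_j=\min\{1/g,\ \frac12\min_{i\ne j}|z_i-z_j|\}$. The discs $|z-z_j|<\rho_j$ and $|z|<1-1/g$ are disjoint. Cauchy's inequality applied to (2.2.1) gives
$$|R|\,(1-1/g)^m\prod_j\rho_j^{n_j}\le\|s\|.$$
Here $n_j$ is the exponent of the node through $z_j$, so $\sum n_j=2\nu(s)$.

For $u\le1/g$, the event $\rho_j<u$ has Haar measure at most $Cgu$. So the mean of $\log(1/\rho_j)$ is at most $\log g+C$. Take logarithms and average. ∎

## §3. Ribbon graphs and the size of sections

In this section $g$ is fixed, and constants may depend on it.

**(3.1)** Let $G$ be a metric ribbon graph of genus $g$, with valences at least three and a single face of perimeter $1$. Glue the boundary of the cylinder $\{\xi\in\mathbb C/\mathbb Z:\operatorname{Im}\xi\ge0\}$ to $G$, and add the point $P=i\infty$. This gives a pointed curve with local coordinate $u=e^{2\pi i\xi}$.

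By Strebel's theorem ([St, §23]), every smooth pointed curve arises from a unique $G$, and the disc $|u|<1$ attains the supremum in (2.1.1). Thus $|du|_{\rm S}=1$.

A trivalent $G$ has $E=6g-3$ edges. Let $f_1,\dots,f_{2E}$ be the edges read around the face, let $\ell_f$ be the length of $f$, and put
$$\Omega=\sum_{i<j}d\ell_{f_i}\wedge d\ell_{f_j}.$$
Kontsevich ([Ko]; see also [Zv]) proved that $|\Omega^d|$ is the same constant multiple of Lebesgue measure on every trivalent cell, and that its total mass is $L^d$. So the probability measure $\mathbf P=|\Omega^d|/L^d$ has the following description: choose a rooted trivalent one-face graph uniformly, and then choose its lengths uniformly in the simplex $\sum\ell_f=1/2$.

**Lemma 3.1.1.** *Let $H$ be a real continuous function on $\mathbb R/\mathbb Z$, and let $\varepsilon>0$. For small $\tau>0$, the region $\operatorname{Im}\xi>\tau H(\operatorname{Re}\xi)$, together with $P$, contains a disc $\varphi$ at $P$ with*
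$$\log|du(\varphi)|\ge-2\pi\tau\Big(\int H+\varepsilon\Big).$$

*Proof.* Choose a polynomial $Q$ with $H<\operatorname{Re}Q<H+\varepsilon$ on the unit circle. Take $\varphi(u)=ue^{-2\pi\tau Q(u)}$, which is univalent for small $\tau$. ∎

**Lemma 3.1.2.** *Almost every point of $\mathcal M_{g,1}(\mathbb C)$ has a neighbourhood in a trivalent cell on which the Strebel metric is smooth, with Chern form $\Omega$.*

*Proof.* Replace the lengths by nearby complex numbers $z_f$ with sum $1/2$, and put $v_j=z_{f_1}+\dots+z_{f_j}$. Take the part of $\mathbb C/\mathbb Z$ above the polygonal line with vertices $v_j$, and glue paired sides by half-turns. This gives a holomorphic family of pointed curves, and $du$ is a holomorphic frame of $L$.

In particular, each cell maps smoothly to moduli space. By Sard's theorem, almost every point is a regular value lying in a trivalent cell. Near such a point $L$ has a smooth unit frame, so the metric is smooth.

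Apply Lemma 3.1.1 to the polygonal line for $z=\ell+i\tau y$, and again with $-y$ in place of $y$. Since the metric is differentiable, we get
$$\log|du|_{\rm S}(\ell+iy)=-\pi\sum_j\ell_{f_j}\operatorname{Im}(v_{j-1}+v_j)+o(|y|).$$
On the real slice, the connection form $\partial\log|du|^2_{\rm S}$ is therefore $\pi i\sum_j\ell_{f_j}\,d(v_{j-1}+v_j)$. Its differential is $-2\pi i\,\Omega$. ∎

**(3.2)** We draw disjoint simple closed curves in a thickening of $G$. They run along the bands of the edges and are joined up inside the vertex discs. The length $\ell(\gamma)$ is the sum of the lengths of the edges traversed, with multiplicity.

A *system of type $h$* is a family $\gamma_0,\dots,\gamma_{g-h}$ of such curves whose pinching gives the topological type $Z_h$, with $\gamma_0$ separating.

**Proposition 3.2.1.** *Suppose the graph of $X$ carries a system of type $h$. Let $\theta>0$ be rational, and put*
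$$T=\theta\,\ell(\gamma_0)^2+\sum_{e\ge1}\ell(\gamma_e)^2.$$
*There is $c>0$ such that, for every $m$ and every $s\in H^0(L^m)$ with $v_{h,\theta}(s)\ge7mT$,*
$$|s|_{\rm S}(X)\le e^{-cm}\|s\|.$$

*Proof.* Put $\alpha_0=\theta$ and $\alpha_e=1$ for $e\ge1$. Let $\tau>0$ be small. In the flat metric of $X$, replace each strand of $\gamma_e$ by a strip of width $\tau\alpha_e\ell(\gamma_e)$. Along each edge $f$, stack the strips symmetrically about $f$, in their given order. If their total width is $\tau W_f$, then $\sum_fW_f\ell_f=T$.

Join the strips by disjoint bands inside discs of radius $R\tau$ about the vertices, where $R$ is a large constant. The metric is conical there, so we may use one fixed figure rescaled by $\tau$. We obtain disjoint annuli homotopic to the $\gamma_e$.

Consider a function that goes from $0$ to $1$ across the $e$-th annulus, is linear across its strips, and is fixed up to rescaling on the joins. Its Dirichlet integral is at most $(\tau\alpha_e)^{-1}+O(1)$. So for small $\tau$ this annulus contains the closure of an essential annulus $\{e^{-\tau\alpha_e}<|z|<1\}$.

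Choose a continuous $H$ with $\int H<1.05\,T$ that exceeds $W_f/2$ on both sides of each edge $f$ and exceeds $R$ near each corner. For small $\tau$, all the annuli lie below the graph of $\tau H$. Lemma 3.1.1 gives a disc $\varphi$ disjoint from them with
$$\log|du(\varphi)|\ge-2.2\,\pi\tau T.$$

Fix such a $\tau$. Then $X$ is the fibre $q_e=e^{-\tau\alpha_e}$ of a plumbing family centred on $Z_h$ and containing $\varphi$. Every monomial of $f_s$ has weight at least $7mT$. Choose an integer $b$ with all $b\alpha_e$ integral. The Schwarz lemma for $\zeta\mapsto f_s((\zeta^{b\alpha_e})_e)$, together with (2.2.1), gives
$$|s|_X(\varphi)|\le e^{-7m\tau T}\|s\|.$$
Since $|du|_{\rm S}=1$, the assertion holds with $c=(7-2.2\pi)\tau T>0$. ∎

**(3.3)** Fix a smooth volume form $dV$ on the compact orbifold $\overline{\mathcal M}_{g,1}(\mathbb C)$, and put $\|s\|_2^2=\int|s|_{\rm S}^2\,dV$.

**Lemma 3.3.1.** *For each compact $K\subset\mathcal M_{g,1}(\mathbb C)$ there is $C_K$ such that $\sup_K|s|_{\rm S}^2\le C_Km^d\|s\|_2^2$ for all $m\ge1$ and $s\in H^0(L^m)$.*

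*Proof.* Use local coordinates $t$ on moduli space given by Beltrami coefficients that vanish on a fixed coordinate disc $z$ at $P$. We claim that, locally uniformly in $t_0$,
$$\log|dz|_{\rm S}(t)\ge\log|dz|_{\rm S}(t_0)+\operatorname{Re}A_{t_0}(t-t_0)-C|t-t_0|^2\tag{3.3.1}$$
for some complex linear form $A_{t_0}$. The submean inequality on the ball of radius $m^{-1/2}$ about $t_0$ then proves the lemma.

Let $\varphi$ be the extremal disc at $t_0$. Pull back by $\varphi$ the Beltrami coefficient of $X_{t_0}\to X_t$. The result $\beta_t$ is holomorphic in $t$, vanishes at $t_0$, and has norm at most $1/2$. It also vanishes on a disc about $0$ of uniform radius, because $\varphi$ lifts through $\varpi$.

Let $w_{t,t'}$ be the quasiconformal map of the sphere fixing $0,1,\infty$ whose coefficient is $\beta_t$ in $\mathbb D$ and the reflection of $\beta_{\overline{t'}}$ outside. It is holomorphic in $(t,t')$ by [AB]. By compactness of normalized quasiconformal maps, the pluriharmonic function $\log|w'_{t,t'}(0)|$ is uniformly bounded. On a smaller neighbourhood its second derivatives are therefore uniformly bounded too.

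Finally, $w_{t,\bar t}$ preserves $\mathbb D$, so $\varphi\circ w_{t,\bar t}^{-1}$ is a disc at $P$ in $X_t$. This gives (3.3.1). ∎

The multiples of one section cannot all be concentrated on a very small set:

**Proposition 3.3.2.** *Let $0\ne F\in H^0(L^{m_0})$, and let $\delta\in(0,1)$ be rational. Let $\mathcal G\subset\mathcal M_{g,1}(\mathbb C)$ be measurable. Suppose that for each $X\in\mathcal G$ there is $c>0$ such that $|s|_{\rm S}(X)\le e^{-cm}\|s\|$ whenever $\delta m/m_0$ is an integer and $s\in H^0(L^m)$ is divisible by $F^{\delta m/m_0}$. Then*
$$1-\mathbf P(\mathcal G)\ge(1-\delta)^d .$$

*Proof.* Let $\Delta$ be the boundary divisor, with defining section $\sigma$. For small rational $\varepsilon>0$ and sufficiently divisible $m$, put
$$V_m=F^{\delta m/m_0}\cdot H^0\big(L^{(1-\delta)m}(-\varepsilon m\Delta)\big).$$

We first confine the maxima of these sections to a compact set. Fix a closed ball $K_0$ in the interior and a smooth metric on $\mathcal O(\Delta)$. For sections of the $m$-th power of a fixed line bundle with a continuous metric, the global supremum is at most $C^m$ times the supremum on $K_0$. This follows from the three circles theorem along chains of balls. Apply it to $s/\sigma^{\varepsilon m}$ and use (2.1.2). We get
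$$|s|_{\rm S}\le(C|\sigma|^\varepsilon)^m\|s\|\qquad(s\in V_m).$$
So $\|s\|$ equals the supremum over a compact subset of the interior that does not depend on $m$. By Lemma 3.3.1, $\|s\|^2\le Cm^d\|s\|_2^2$ on $V_m$.

Let $B_m(X)=\sup_{0\ne s\in V_m}|s|^2_{\rm S}(X)/\|s\|_2^2$. Then $\int B_m\,dV=\dim V_m$. The functions $m^{-d}B_m$ are uniformly bounded, and they tend to $0$ at every point of $\mathcal G$.

Wherever a metric is smooth, the local Morse inequality [Be] bounds $\limsup d!\,m^{-d}B_m\,dV$ by the absolute value of the top power of its Chern form. By Lemma 3.1.2 and Fatou's lemma,
$$\operatorname{vol}\big((1-\delta)L-\varepsilon\Delta\big)\le(1-\mathbf P(\mathcal G))\,L^d.$$
As $\varepsilon\to0$, the left side tends to $(1-\delta)^dL^d$, since $L$ is nef. ∎

## §4. Short curves on random ribbon graphs

**(4.1)** This section is combinatorial. Its purpose is to prove the following result.

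**Theorem 4.1.1.** *For every sufficiently small $\delta>0$ there is $C_\delta$ with the following property. For all large $g$, with $\mathbf P$-probability at least $1-e^{-5\delta g}$, the graph carries a system of some type $h\in[\delta g/2,\delta g]$ such that*
$$\ell(\gamma_0)\le\delta^{3/4},\qquad\sum_{e\ge1}\ell(\gamma_e)^2\le C_\delta\,g^{-1/7}.$$

A *word* with $n$ *chords* is a perfect matching of the positions $1,\dots,2n$. The *density* of a set of such words is its cardinality divided by $(2n-1)!!$.

A *weighting* assigns nonnegative numbers, of sum at most $1$, to the positions and to the gaps between them. The weight $\operatorname{wt}$ of an interval is the sum over its positions and its interior gaps.

A rooted one-face graph with a spanning tree gives a weighted word. Read the sides of the face starting at the root, and keep the edges outside the tree as chords. A position has the length of its edge as weight. A gap has the total length of the tree sides in it.

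Suppose two chords cross, so that cyclically the word is $A\,a\,B\,b\,C\,a'\,D\,b'$. Deleting the two edges leaves a graph with the same spanning tree and one face, which reads $A\,D\,C\,B$. We call this a *move*. It deletes four positions and exchanges $B$ with $D$.

Each move produces a curve. Regard the old thickened graph as the new one with a collar and two bands attached. The added layer has genus one and two boundary circles. In it, follow $D$ in the collar, then the band $b$, then $B$ backwards, then the band $a$. This simple closed curve $\gamma$ crosses the band $a$ once, and the outer boundary is connected. So $\gamma$ does not separate the layer. Moreover,
$$\ell(\gamma)\le\operatorname{wt}[a,b]+\operatorname{wt}[a',b'].\tag{4.1.1}$$

Successive moves give curves in successive layers. After $g-h$ moves, these curves and the boundary of the remaining thickened graph form a system of type $h$.

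**(4.2)** We look for configurations in which one expensive move makes many cheap moves available. Fix $\delta$ and an integer $t$ larger than an absolute constant. Let $g$ be large in terms of both. Assume $\delta g\le n\le2g$, and put
$$w=\lfloor g^{4/7}\rfloor,\qquad k=\lfloor\sqrt w/t^2\rfloor .$$

A *$t$-ladder* consists of $2k$ chords $\{a_i,a_i'\}$, $\{b_i,b_i'\}$ satisfying the following conditions.

(i) $a_k<\dots<a_1<b_1<\dots<b_k$, and $[a_k,b_k]$ has at most $w$ positions.

(ii) $a_i'<b_i'$, and $[a_i',b_i']$ has at most $400tn/w$ positions. These intervals are disjoint from one another and from $[a_k,b_k]$.

The ladder is *light* if $\operatorname{wt}[a_k,b_k]\le16w/n$ and $\operatorname{wt}[a_i',b_i']\le400t/w$ for every $i$.

To *remove* a ladder, perform the moves for $i=1,\dots,k$ in this order. Put
$$x_i=\operatorname{wt}[a_i',b_i'],\qquad y_i=\operatorname{wt}[a_i,b_i]-\operatorname{wt}[a_{i-1},b_{i-1}],$$
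where terms of index $0$ are zero. The move $i-1$ replaces $[a_{i-1},b_{i-1}]$ by something of weight at most $x_{i-1}$. By (4.1.1), the $i$-th curve has length at most $y_i+x_{i-1}+x_i$. So the $k$ curves of a light ladder satisfy
$$\sum\ell(\gamma)^2\le3(16w/n)^2+6k(400t/w)^2.\tag{4.2.1}$$

Call a word *$t$-poor* if, for some weighting, it has no light $t$-ladder.

**Lemma 4.2.1.** *The $t$-poor words with $n$ chords have density at most $t^{-n/200}$.*

*Proof.* Divide the positions into consecutive *windows* of size $w$, the last possibly shorter. There are at most $3n/w$ windows. The words in which at least $n/2$ chords have both ends in one window have density at most $4^n(w/n)^{n/2}$. We set these aside.

*Step 1: selecting positions.* Take a remaining poor word, with a weighting that shows it to be poor. Colour the windows red and blue so that at least $n/4$ chords have ends of different colours. A random colouring shows that this is possible. Mark the red ends of these chords.

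Discard the marks in windows with fewer than $w/24$ marks, and in windows of weight greater than $16w/n$. At least $n/4-n/8-n/16=n/16$ marks remain.

Let $W$ be a window with $p_0\ge w/24$ remaining marks. List their partners in increasing order, and cut the list into consecutive *groups* of $t$. The intervals spanned by the groups are disjoint. Discard the following groups, with the corresponding marks:

- the incomplete group;
- the group whose span meets $W$, of which there is at most one;
- the groups whose span has weight greater than $8t/p_0$;
- the groups whose span has more than $16tn/p_0$ positions.

This discards at most $p_0/4+2t\le p_0/2$ marks. Each surviving span has weight at most $400t/w$ and at most $400tn/w$ positions.

Let $I$ be the set of surviving marks. Then $|I|\ge n/32$, and no chord has both ends in $I$. Each nonempty $I\cap W$ has a number $p\ge w/48$ of elements, divisible by $t$. Let $\sigma_W$ be the bijection from the partners of $I\cap W$ to $I\cap W$. The surviving groups are again the consecutive blocks of $t$ partners.

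Call two partners $x<y$ in one group *ascending* if $\sigma_W(x)<\sigma_W(y)$. Any $k$ ascending pairs from distinct groups with nested images would form a light ladder. Call a bijection *deficient* if it has no such $k$ pairs. Thus every $\sigma_W$ is deficient.

*Step 2: counting deficient bijections.* We claim that their proportion among all $p!$ bijections is at most $(Ct^{-1/4})^p$.

In each group choose a maximal family of disjoint ascending pairs. The bijection is decreasing on the unpaired elements of each group.

Suppose first that at least $p/2$ elements are unpaired. There are at most $2^p$ choices for the set of these elements. If this set has $m_j$ elements in the $j$-th group, the probability of being decreasing on each part is
$$\prod_j\frac1{m_j!}\le\prod_j(e/m_j)^{m_j}\le(2e/t)^{p/2},$$
by convexity of $x\log x$.

Otherwise there are $q=\lceil p/4\rceil$ disjoint ascending pairs, which can be specified in at most $2^pt^q$ ways. By deficiency, no $kt$ of them have nested images. For fixed pairs, a uniform bijection induces a uniform matching on $2q$ ordered points.

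We count these matchings as in the classical argument for monotone subsequences. A matching without $kt$ nested chords is a union of at most $kt$ matchings without nesting. Each of these is determined by its sets of left and right ends. So there are at most $(2kt)^{2q}$ such matchings. As $q\ge w/192$, this case contributes at most
$$2^pt^q\,\frac{(2kt)^{2q}}{q!}\le2^p\Big(\frac{4ek^2t^3}{q}\Big)^q\le2^p(C/t)^q.$$
The claim follows.

*Step 3: conclusion.* There are at most $4^n$ choices for $I$. Fix $I$, the partner set of each $I\cap W$, and the other chords. The bijections $\sigma_W$ then vary independently. So the density of poor words is at most
$$4^n(w/n)^{n/2}+4^n(Ct^{-1/4})^{n/32}\le t^{-n/200}.\qquad∎$$

**(4.3)** To repeat the removal, we must know that it cannot send too many words into the poor set.

**Lemma 4.3.1.** *Let $\mathcal B$ be a set of words with $n-2k$ chords, of density $\beta$. The words with $n$ chords having a $t$-ladder whose removal gives a word in $\mathcal B$ have density at most $t^{6k}\beta$.*

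*Proof.* The positions of the ladder and the resulting word determine the original word. The number of choices of positions is at most
$$2n\binom w{2k}\Big(2n\cdot\frac{400tn}{w}\Big)^k\le(Ct^5n^2)^k.$$
On the other hand, $(2n-1)!!/(2n-4k-1)!!\ge n^{2k}$. ∎

**Proposition 4.3.2.** *Let $\Lambda>1$, and let $g$ be large in terms of $\delta$ and $\Lambda$. Outside a set of density at most $\Lambda^{-g}$, every word with $2g$ chords has the following property. For every weighting, there is a sequence of moves that ends with $2h$ chords, where $\delta g/2\le h\le\delta g$, and whose curves satisfy $\sum\ell(\gamma)^2\le C_{\delta,\Lambda}\,g^{-1/7}$.*

*Proof.* Put $n_j=2g(0.999)^j$. We choose integers $t_0\le t_1\le\cdots$ below, independent of $g$. If the current number $n$ of chords satisfies $n>2\delta g$ and $n_j<n\le n_{j-1}$, remove a light $t_j$-ladder. Stop when $n\le2\delta g$. The number of stages $j$ is bounded in terms of $\delta$, and the successive values of $n$ do not depend on the word.

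The procedure can fail only by reaching a $t_j$-poor word during some stage $j$. Suppose that word has $n$ chords. Each chord removed with parameter $t$ costs a factor $t^3$ in Lemma 4.3.1, and $n_{j-1}-n\le n/999$. So the initial words from which *some* sequence of ladder removals leads to such a word have density at most
$$t_{j-1}^{6g}\;t_j^{3n/999}\;t_j^{-n/200}\le t_{j-1}^{6g}\;t_j^{-2\delta g/1000}.$$
Choose $t_j$ successively so that this is at most $(4\Lambda)^{-g}$. Summing over the at most $2g$ values of $n$ gives the required exceptional set.

For any other word the procedure succeeds with every weighting, and it ends with $h\in[\delta g/2,\delta g]$. It removes $O(g/\sqrt w)$ ladders and produces at most $g$ curves. By (4.2.1),
$$\sum\ell(\gamma)^2\le C_{\delta,\Lambda}\Big(\frac{w^{3/2}}{g}+\frac g{w^2}\Big)\le C_{\delta,\Lambda}\,g^{-1/7}.\qquad∎$$

**(4.4)** *Proof of Theorem 4.1.1.* By [WL], the number of rooted trivalent one-face graphs of genus $g$ is
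$$\frac{2\,(6g-3)!}{12^g\,g!\,(3g-2)!}\ \ge\ C^{-g}g^{2g}.\tag{4.4.1}$$
We exclude four events, each of probability at most $e^{-6\delta g}$ for large $g$.

*The spanning tree.* Put $r=\lceil\log_2(1/\delta)\rceil$, $V=4g-2$ and $j=\lceil\delta g\rceil$. Pair the half-edges at $V$ labelled trivalent vertices uniformly at random. A cycle of length $l$ can be specified in at most $(6V)^l$ ways. Any $b\le V$ specified edges are present with probability at most $V^{-b}$. Hence the probability of having $j$ vertex-disjoint cycles of length at most $2r$ is at most
$$\Big(\sum_{l\le2r}6^l\Big)^j\Big/\,j!\,.$$
By (4.4.1), the pairing is connected with one face with probability at least $C^{-g}$. So under $\mathbf P$ the event above still has superexponentially small probability. We exclude it.

Choose a maximal set of vertices at mutual graph distance greater than $2r$, and call them centres. The balls of radius $r$ about the centres are disjoint. Each has at least $2^r$ vertices or contains a cycle of length at most $2r$. So there are at most $5\delta g$ centres.

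Take a spanning forest rooted at the centres, of depth at most $2r$. Complete it to a spanning tree by adding at most $5\delta g$ edges.

*The nonseparating curves.* A rooted graph with a spanning tree is determined by its word, the positions of the tree sides, and their noncrossing pairing. So each word arises at most $C^g$ times. Since $(4g-1)!!\le C^gg^{2g}$, (4.4.1) shows that a set of words of density $\Lambda^{-g}$ has probability at most $(C/\Lambda)^g$.

Take $\Lambda$ large and exclude the exceptional set of Proposition 4.3.2. That proposition gives $\gamma_1,\dots,\gamma_{g-h}$.

*The separating curve.* The remaining graph has at most $7\delta g$ edges outside the forest. Prune its leaves repeatedly. What is left lies in the union of those edges and the forest paths from their ends to the centres. So it has at most $b=\lfloor7\delta g(4r+1)\rfloor$ edges. Let $\gamma_0$ be the boundary of its thickening. Its length is twice the total length of these edges.

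Write $\ell_f=\xi_f/(2\sum\xi)$, where the $\xi_f$ are independent exponential variables of mean $1$. By Chernoff's bound, $\sum\xi<E/2$ has probability at most $e^{-E/6}$. Similarly, the probability that some $b$ of the $\xi_f$ have sum greater than $\delta^{3/4}E/2$ is at most
$$\binom Eb2^b\exp(-\delta^{3/4}E/4).$$
The logarithm of the first two factors is $O(\delta\log^2(1/\delta)\,g)$. So for small $\delta$ both probabilities are at most $e^{-6\delta g}$. Outside these two events, $\ell(\gamma_0)\le\delta^{3/4}$.

Finally, $4e^{-6\delta g}\le e^{-5\delta g}$ for large $g$. ∎

## §5. The multiplicity estimate and essential minima

**(5.1)** We now combine §§3 and 4 with the factorization of Lemma 2.2.1.

**Theorem 5.1.1.** (Multiplicity Estimate) *There is an absolute constant $A$ such that $\mu_g\le Ag^{-1/7}$ for all $g\ge1$.*

*Proof.* Fix a rational $\delta\le1/4$, small enough for Theorem 4.1.1 and such that
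$$14\,\delta^{1/2}(2/\delta)^{1/7}\le1/2.$$
Let $g_0$ be such that the theorem applies for $g\ge g_0$. Choose $A\ge14C_\delta/\delta$ so that the assertion holds for $g<g_0$.

Let $g\ge g_0$, and assume the assertion in smaller genus. Choose a rational $\theta$ between $A(\delta g/2)^{-1/7}$ and twice this number. Then $\theta\ge\mu_h$ for all $h\in[\delta g/2,\delta g]$.

Suppose that a nonzero $F\in H^0(L^{m_0})$ satisfies
$$\delta\,\nu(F)/m_0>7\big(\theta\delta^{3/2}+C_\delta g^{-1/7}\big).\tag{5.1.1}$$
Let $\mathcal G$ be the set of curves whose graphs carry a system as in Theorem 4.1.1. Take $X\in\mathcal G$, with a system of type $h$. If $s\in H^0(L^m)$ is divisible by $F^{\delta m/m_0}$, then Lemma 2.2.1 gives
$$v_{h,\theta}(s)\ge\delta m\,\nu(F)/m_0 .$$
By (5.1.1), Proposition 3.2.1 applies to $s$. Hence $\mathcal G$ satisfies the hypothesis of Proposition 3.3.2, and
$$e^{-5\delta g}\ge1-\mathbf P(\mathcal G)\ge(1-\delta)^{3g-2}\ge e^{-4\delta g}.$$
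This is a contradiction. Therefore
$$\mu_g\le7\theta\delta^{1/2}+7\delta^{-1}C_\delta g^{-1/7}\le Ag^{-1/7}.\qquad∎$$

Together with Proposition 2.3.1 and (2.1.2), this gives the following bound.

**Corollary 5.1.2.** *Every nonzero section $s$ of $L^m$ on $\overline{\mathcal M}_{g,1}$ over $\mathbb Z$ satisfies*
$$\sup|s|_{\rm TZ}\ge\exp(-Cm\,g^{-1/7}\log g).$$

**(5.2)** Next we compare the two heights by means of the classical Wronskian.

**Proposition 5.2.1.** *Let $(X,P)$ be a smooth pointed curve over $\overline{\mathbb Q}$, where $P$ is not a Weierstrass point. Then*
$$h_{\rm F}(X)\le\frac{g(g+1)}2\,h_{\rm TZ}(X,P)+\frac32g\log g+Cg .$$

*Proof.* Taking jets of order $g-1$ of differentials at $P$, and then determinants, gives a morphism $\lambda\to L^{g(g+1)/2}$ over $\mathbb Z$. It is nonzero at $(X,P)$. So it suffices to bound its archimedean norm by $(Cg^{3/2})^g$.

Write the punctured complex curve as $\Gamma\backslash\mathbb H$, with cusp at $\infty$ of width $1$. By Shimizu's lemma, the horoballs $\gamma^{-1}\{\operatorname{Im}z>1\}$, for $\gamma\in\Gamma_\infty\backslash\Gamma$, are disjoint. If $\operatorname{Im}\gamma z>1/g$, the corresponding horoball contains a hyperbolic unit disc lying within distance $\log g+2$ of $z$. Comparing areas, there are at most $Cg$ such cosets. Thus $\varpi$ is at most $Cg$-to-one on $0<|q|<e^{-2\pi/g}$.

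Let $\eta$ be a differential of norm $1$, with $\varpi^*\eta=\sum_{j\ge1}a_jq^{j-1}dq$. Integrating over this disc gives
$$\pi\sum_j|a_j|^2e^{-4\pi j/g}/j\le Cg.$$
So $|a_j|\le Cg$ for $j\le g$. The norm of the Wronskian is the absolute value of the determinant of these coefficients for an orthonormal basis. Hadamard's inequality finishes the proof. ∎

**(5.3)** We can now prove the main results.

**Theorem 5.3.1.** *For every $g\ge2$,*
$$-C\,\frac{\log g}{g}\le\operatorname{ess}(h_{\rm TZ},\mathcal M_{g,1})\le C\,\frac{\log g}{g^{1/7}}.$$
*In particular, the essential minimum of the Takhtajan–Zograf height tends to $0$ as $g\to\infty$.*

*Proof.* Bost's inequality ([Bo]) gives $h_{\rm F}\ge-Cg$. The lower bound follows from Proposition 5.2.1, because the Weierstrass locus is a proper closed subset.

For the upper bound we use the theorem of Qu–Yin [QY], which extends that of Ballaÿ [Ba]. It states that an adelic line bundle $\overline N$ on an integral projective variety over $\mathbb Q$ with $\operatorname{ess}(\overline N)\ge0$ is pseudo-effective. That is, $n\overline N+\overline B$ is big for every $n\ge1$ and every big adelic line bundle $\overline B$.

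A power of $\overline L=(L,|\cdot|_{\rm TZ})$ descends, with its continuous metric, to the coarse moduli space, which is normal and projective over $\mathbb Z$. Write $\overline L(c)$ for the rescaling that adds $c$ to all heights. Since $L$ is big, $\overline L(c_0)$ is big for some $c_0$.

Let $c$ be the essential minimum. Then $n\overline L(-c)+\overline L(c_0)$ is big for every $n$. So for some $m\ge1$ there is a nonzero integral section of $L^m$ with
$$\sup|s|_{\rm TZ}\le\exp\Big(-m\,\frac{nc-c_0}{n+1}\Big).$$
Apply Corollary 5.1.2 and let $n\to\infty$. ∎

**Theorem 5.3.2.** *For every $g\ge2$, the curves $X$ over $\overline{\mathbb Q}$ with*
$$h_{\rm F}(X)\le C\,g^{13/7}\log g$$
*are Zariski dense in $\mathcal M_g$.*

*Proof.* By Theorem 5.3.1, the pointed curves with $h_{\rm TZ}\le Cg^{-1/7}\log g$ are Zariski dense. They remain so after the Weierstrass locus is removed. Apply Proposition 5.2.1 and forget the marked point. ∎

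**Corollary 5.3.3.** *On a Zariski dense set of curves of genus $g$, the normalized Arakelov self-intersection $\omega^2$ and the normalized logarithm of the stable discriminant are both $O(g^{13/7}\log g)$.*

*Proof.* Both quantities are nonnegative. By the Noether formula ([Fa], [MB]), their sum is $12h_{\rm F}$ minus the mean of Faltings' delta invariant over the complex places, up to $O(g)$. The delta invariant is at least $-Cg$ by [Wi]. ∎

*Remark 5.3.1.* Theorem 5.3.1 determines the limit but not the rate of convergence, and we have no lower bound matching Theorem 5.3.2. The exponent $1/7$ comes from the choice of $w$ in (4.2), and we do not expect it to be optimal. The lower bound $g^{7/6-\varepsilon}$ of Guth, Parlier and Young [GPY] for the total length of pants decompositions suggests that short curves alone will not bring the exponent $13/7$ below $4/3$.
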